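\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\title{Hypergeometric multisums and
irregular Gauss-Manin connections}
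\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\begin{abstract}
We determine which holonomic sequences, in any number of
indices, are finite multiple sums of proper hypergeometric
terms with arbitrary complex parameters. They are exactly
those whose generating series, convergent or not, satisfies a
system built from exponentially twisted Gauss-Manin
connections. We also give an integer sequence with a
three-term recurrence which is not such a sum. Thus the
converse of the Wilf-Zeilberger theorem, which Garoufalidis
refuted for balanced sums of factorials, fails for
unrestricted multisums as well. Our main tool is a way to
recover the formal solutions at an irregular singular point
from the parallel transport by finite summations.
\end{abstract}

\section{Introduction}\label{sec:1}

The theory of Wilf and Zeilberger \cite{W-Z} rests on the
fact that a finite multiple sum of proper hypergeometric terms
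is holonomic, i.e.\ satisfies enough linear recurrences with
polynomial coefficients. It is natural to ask conversely which
holonomic sequences can be written as such sums. For a single
hypergeometric term this is the Wilf-Zeilberger conjecture,
settled in a corrected form by Payne \cite{P} and
Abramov-Petkov\v{s}ek \cite{A-P}. For sums of products of
binomial coefficients, Bostan-Lairez-Salvy \cite{B-L-S} showed
that in one index one obtains precisely the diagonals of
rational functions. As to general sums, Garoufalidis \cite{G}
records the conjecture, communicated to him by Zeilberger,
that every holonomic sequence is a multisum. He proved that
balanced sums of factorials give $G$-functions, and deduced
that a certain solution of
\begin{equation}\label{GEX}
(2n+1)a_{n+2}-(7n+11)a_{n+1}+(2n+1)a_n=0
\end{equation}
is not a sum of this special kind. His obstruction is an
irrational exponent. It disappears as soon as Pochhammer
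symbols with irrational parameters are allowed, and we will see
that every solution of \eqref{GEX} is then a multisum.
Moreover unbalanced sums lead to irregular singularities and
divergent series, to which the theory of $G$-functions does not
apply. In this paper we solve the converse problem with no
restriction on the balance, the parameters or the number of
indices.

\medskip
To state the answer we need some definitions. We write
$\NN=\{0,1,2,\ldots\}$, $|n|=n_1+\cdots+n_m$ for $n\in\NN^m$,
and $(c)_l=c(c+1)\cdots(c+l-1)$ for $l\in\NN$.

\begin{definition}\label{MS}
(cf.\ \cite{W-Z}, \cite{G}) A basic multisum is a function on
$\NN^m$ of the form
\begin{equation}\label{BMS}
a(n)=\sum_{k\in\NN^r,\ (n,k)\in\Pi}
\xi^n\eta^k\prod_{j=1}^J
\bigl((c_j)_{l_j(n,k)}\bigr)^{\e_j}.
\end{equation}
Here $\xi\in(\CC^*)^m$, $\eta\in(\CC^*)^r$,
$c_j\in\CC\setminus(-\NN)$ and $\e_j=\pm1$. The set
$\Pi\subset\RR_{\geq0}^{m+r}$ is a rational polyhedron on which
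$|k|\leq C(|n|+1)$ for some $C$, and the $l_j$ are affine forms
with integer coefficients which are non-negative on $\Pi$.
A multisum is a finite $\CC$-linear combination of basic ones.
We denote by $\M\subset\CC[[z_1,\ldots,z_m]]$ the space of the
generating series $\sum a(n)z^n$ of multisums.
\end{definition}

The finite sums of proper terms in the sense of \cite{W-Z} over
polyhedral ranges are all of this form. Indeed, one subdivides
the range according to the signs of the indices and of the
affine forms, uses $(c)_{-l}=(-1)^l/(1-c)_l$, and expresses
polynomial factors by quotients of factorials.

Set $K_m=\CC(z_1,\ldots,z_m)$. By a differential module over
$K_m$ we mean a finite-dimensional $K_m$-vector space with an
integrable connection. For $F\in\CC[[z]]$ let $M_F$ be the
$K_m$-span of all the derivatives of $F$ in the fraction field
of $\CC[[z]]$.

\begin{theorem}\label{WZT}
(Wilf-Zeilberger \cite{W-Z}, Lipshitz \cite{L})
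If $F\in\M$, then $M_F$ is finite-dimensional.
\end{theorem}

Let $X$ be a smooth affine complex variety. To a regular
function $f$, invertible regular functions $g_1,\ldots,g_b$ on
$X$ and $\alpha_1,\ldots,\alpha_b\in\CC$ we attach the rank-one
connection
\begin{equation}\label{RK1}
\LL=\sho_X\, e^f g_1^{\alpha_1}\cdots g_b^{\alpha_b}
=\Bigl(\sho_X,\ d+df+\sum_{i=1}^b\alpha_i\frac{dg_i}{g_i}\Bigr).
\end{equation}
For a morphism $\pi:X\longrightarrow\CC^m$ the $\D$-module
direct image $\pi_+\LL$ has holonomic cohomology modules (see
\cite{H-T-T}). Their generic fibers are differential modules
over $K_m$. They are the relative de Rham cohomology groups of
$\LL$, and we call them twisted Gauss-Manin modules. In general
their singularities are irregular.

\begin{definition}\label{EGO}
(cf.\ Kontsevich \cite{Ko}) We denote by $\E_m$ the smallest
class of differential modules over $K_m$ which contains the
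twisted Gauss-Manin modules and is closed under submodules,
quotients and extensions.
\end{definition}

We can now give our two main results.

\begin{theorem}\label{MTM}
A function $a:\NN^m\longrightarrow\CC$ is a multisum if and
only if its generating series $F$ satisfies $M_F\in\E_m$.
\end{theorem}

Every module of rank one over $\CC(z)$ has the form
\eqref{RK1}. Since the generating series of a solution of
\eqref{GEX} satisfies an inhomogeneous equation of order one,
that solution is a multisum. Nevertheless the conjecture above
remains false for the most general multisums.

\begin{theorem}\label{CEX}
The sequence of integers $1,1,1,73,673,172369,\ldots$ defined by
\begin{equation}
u_0=u_1=1,\qquad u_{n+1}=u_n+4n(n-1)(2n-1)^2u_{n-1}
\end{equation}
is not a multisum.
\end{theorem}

On the positive side, Theorem \ref{MTM} and its proof yield
closed forms in two large classes of examples.

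\begin{corollary}\label{FSO}
Let $M$ be a module in $\E_1$, or a rigid irreducible
differential module over $\CC(z)$ with arbitrary singularities.
Let $H(s)s^Re^{Q(s)}$ be a formal fundamental matrix of $M$ in
Turrittin's normal form at any point of $\PP^1$, where $s$ is a
root of $z-z_0$ or of $1/z$. Then the entries of $H$ belong to
$\M[1/s]$.
\end{corollary}

\begin{corollary}\label{MOM}
Let $X$ and $\LL$ be as above, with $X$ of dimension $d$. For
regular functions $P_1,\ldots,P_m$ and a regular $d$-form
$\omega$ on $X$, the coordinates of the class
$[P_1^{n_1}\cdots P_m^{n_m}\omega]$ in any basis of
$H^d_{\rm dR}(X,\LL)$ are multisums in $n$.
\end{corollary}

\noindent No non-degeneracy is assumed in Corollary \ref{MOM}.
It applies to the moments of $e^fg^{\alpha}\omega$ over the
rapid decay cycles of Hien \cite{H}, and to the reduction of
Feynman integrals to master integrals in the setting of
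\cite{B-B-K-P}.

Theorem \ref{MTM} and the corollaries are proved in Section
\ref{sec:4}, and Theorem \ref{CEX} in Section \ref{sec:5}. For
untwisted Gauss-Manin connections in one variable our result is
close in spirit to Ayoub's description of series of periods in
\cite{Ay1} and \cite{Ay2}, which uses motives. Our method is
different. We integrate out one variable at a time, and show
that each such step requires only the formal solutions of the
previous connection at its singular points.

\section{Operations on multisums}\label{sec:2}

In this section we collect the stability properties of $\M$
which will be used later. We extend multisums by zero from
$\NN^m$ to $\ZZ^m$ and use the letter $\M$ for any set of
variables. A vector or a matrix is said to be in $\M$ if its
entries are.

\begin{lemma}\label{OP1}
\begin{enumerate}[{\rm (i)}]
\item Pointwise products of multisums and indicator functions
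of rational polyhedra are multisums. A multisum remains one
when it is viewed as a function of more indices.
\item If a multisum $b(n,k)$ vanishes for $|k|>C(|n|+1)$, then
$\sum_kb(n,k)$ is a multisum.
\item If $a$ is a multisum and
$\varphi:\ZZ^{m'}\longrightarrow\ZZ^m$ is affine, then the
restriction of $a\circ\varphi$ to $\NN^{m'}$ is a multisum.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear from the definition. For (ii), take $C$ to be
an integer and sum each basic constituent of $b$ over
$|k|\leq C(|n|+1)$. For (iii), apply (ii) to the product of
$a(k)$ and the indicator function of $\{k=\varphi(n)\}$.
\end{proof}

\begin{lemma}\label{OP2}
\begin{enumerate}[{\rm (i)}]
\item $\M$ is a ring. It contains all algebraic power series,
$e^{z_1}$, and $(1-z_1)^{\alpha}$ for $\alpha\in\CC$.
\item If all the first derivatives of $F$ are in $\M$, then so
is $F$.
\item If $F\in\M$ and $\varphi_1,\ldots,\varphi_m$ are algebraic
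power series without constant term, then
$F(\varphi_1,\ldots,\varphi_m)\in\M$.
\item Let $\sum_nz^nF_n(x)\in\M$, let $D(x)$ be an algebraic
power series and $l$ an affine form with coefficients in $\NN$.
Then $\sum_nz^nD(x)^{l(n)}F_n(x)\in\M$.
\item Let $\sum_nz^nF_n(x)\in\M$, where $F_n$ is a polynomial of
degree $\leq C(|n|+1)$. Then $\sum_nz^nF_n(x+x^0)\in\M$ for
every complex vector $x^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{OP1} the convolution $\sum_ka(k)b(n-k)$ of two
multisums is a multisum. So $\M$ is a ring, and it contains the
polynomials. For $e_j\in\NN^m\setminus\{0\}$ the coefficient of
$z^n$ in $(1-\sum_j\lambda_jz^{e_j})^{-1}$ is the sum of
$\lambda^k|k|!/\prod_j k_j!$ over $\sum_jk_je_j=n$. Hence $\M$
contains the rational power series. By Denef-Lipshitz
\cite[Theorem 6.2]{D-L}, the coefficients of an algebraic power
series in $m$ variables have the form $b(n,n)$, where $b$ is the
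coefficient function of a rational power series in $2m$
variables. The remaining two series in (i) are visibly in $\M$.

For (ii), multiply the coefficients of
$\sum_iz_i\partial_iF$ by $(|n|-1)!/|n|!$ on $|n|\geq1$.
For (iii), the coefficient $b(n,k)$ of $z^n$ in $\varphi^k$ is a
multisum, because its generating series
$\prod_i(1-w_i\varphi_i)^{-1}$ is algebraic. It vanishes for
$|k|>|n|$, and we apply Lemma \ref{OP1} (ii) to $a(k)b(n,k)$,
where $a$ is the coefficient function of $F$. Similarly the
coefficient of $x^i$ in $D^j$ is a multisum in $(i,j)$. We put
$j=l(n)$ and take a convolution in $i$ to get (iv). Part (v)
follows from the binomial theorem and Lemma \ref{OP1} (ii).
\end{proof}

The next lemma will separate the exponential factors at an
irregular singular point. Let $t$ be a finite, possibly empty,
set of variables.

\begin{lemma}\label{SEP}
Let $\gamma_1,\ldots,\gamma_d\in\CC[[t]]$ be algebraic and
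invertible, and let $p_n,p_{n,j}\in\CC[[t]][v]$ be polynomials
of degree $\leq2n$. If
\begin{equation}
\sum_{n\geq0}s^n\Bigl(p_n(v)+\sum_{j=1}^d
p_{n,j}(v)e^{\gamma_jv}\Bigr)\in\M
\end{equation}
as a series in $(s,v,t)$, then $\sum_ns^np_n(v)\in\M$.
\end{lemma}

\begin{proof}
The operation $v^k\mapsto k!\,v^k$ and its inverse preserve
$\M$. The former sends $v^ie^{\gamma v}$ to
$i!\,v^i(1-\gamma v)^{-i-1}$. Set $N=2n+1$ and
$D=\prod_j(1-\gamma_jv)$. Then the coefficient of $s^n$ is sent
to $\tilde{p}_n+r_n/D^N$, where $\tilde{p}_n$ is the image of
$p_n$ and $r_n$ is a polynomial of degree $<dN$. By Lemma
\ref{OP2} (iv), the polynomials $\psi_n=D^N\tilde{p}_n+r_n$ of
degree $<(d+1)N$ satisfy $\sum s^n\psi_n\in\M$. Since
$D^*=\prod_j(v-\gamma_j)$ is invertible in $\CC[[t,v]]$, we may
set
\begin{equation}
\chi_n=(D^*)^{-N}v^{(d+1)N}\psi_n(1/v)
=v^N\tilde{p}_n(1/v)+O(v^{N+1}).
\end{equation}
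By Lemmas \ref{OP1} (iii) and \ref{OP2} (iv) we have
$\sum s^n\chi_n\in\M$. For every $k\geq0$ the coefficient of
$v^k$ in $\tilde{p}_n$ is that of $v^{N-k}$ in $\chi_n$. We
conclude by Lemma \ref{OP1} (iii).
\end{proof}

\section{A decomposition of the parallel transport
at a singular point}\label{sec:3}

Here we show that the multisum property passes from the
ordinary points of a connection to its singular ones.

Let $X$ be a smooth complex variety and $x\in X$. A system of
algebraic local coordinates identifies $\widehat{\sho}_{X,x}$
with a ring of formal power series. By Lemma \ref{OP2} the
subring $\M\subset\widehat{\sho}_{X,x}$ contains $\sho_{X,x}$
and is independent of the coordinates. Let $E$ be an algebraic
vector bundle with an integrable connection on $X$. A solution
of $E$ at $x$ is a horizontal $\sho_{X,x}$-linear map
$E_x\longrightarrow\widehat{\sho}_{X,x}$. If a local basis,
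written as a column $\mathbf{e}$, satisfies
$\nabla\mathbf{e}=\Omega\mathbf{e}$, then the solutions
correspond to the columns $y$ with $dy=\Omega y$.

\begin{definition}\label{SUM}
We call $E$ summable if at every point of $X$ all its solutions
take values in $\M$. We denote by $\CS_m$ the class of the
generic fibers of summable connections on non-empty Zariski
open subsets of $\CC^m$.
\end{definition}

\begin{lemma}\label{STA}
\begin{enumerate}[{\rm (i)}]
\item The connections \eqref{RK1} are summable.
\item Summability is preserved by subconnections, quotients,
tensor products, inverse images and finite \'etale direct
images.
\item On a Zariski open subset of $\CC^m$ it is also preserved
by duals and extensions.
\end{enumerate}
\end{lemma}

\begin{proof}
Summability means that a fundamental matrix $Y$ at each point is
in $\M$. So (i) and (ii) follow from Lemma \ref{OP2} (i) and
(iii). A closed rational $1$-form on $\CC^m$ has the form
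$df+\sum\alpha_idg_i/g_i$ with $f$ rational and the $g_i$ the
equations of its polar components. Indeed, after removing its
residues we obtain a form without periods. Applying this to
$d\log\det Y$, we get $(\det Y)^{-1}\in\M$ by (i), and hence
$Y^{-1}\in\M$. An extension has a fundamental matrix
\begin{equation}
\begin{pmatrix}Y_1&0\\ Y_2Z&Y_2\end{pmatrix},
\qquad dZ=Y_2^{-1}\Omega_{21}Y_1,
\end{equation}
and $Z\in\M$ by Lemma \ref{OP2} (ii).
\end{proof}

The idea of recovering the solutions at a singular point from
the Taylor expansion at a generic one is familiar from $p$-adic
transfer theorems (see Christol \cite{C}). We need an exact
version of it which allows irregular singularities.

\begin{proposition}\label{TRA}
If $F\in\CC[[z_1,\ldots,z_m]]$ and $M_F\in\CS_m$, then $F\in\M$.
\end{proposition}

\begin{proof}
We may assume $F\neq0$. Let $y$ be a column formed by a basis of
$M_F$, with first entry $F$, and let $r$ be its length.
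Substitute
\begin{equation}\label{SUB}
z=(s^{\nu},s^{\nu}t_1,\ldots,s^{\nu}t_{m-1}),
\end{equation}
where $\nu\geq1$ will be chosen shortly. Then
$y\in\CC(t)((s))^r$ satisfies an integrable system
$\partial_sy=Ay$, $\partial_{t_i}y=A_iy$ with rational
coefficients, which is summable on a non-empty Zariski open set.

\medskip\noindent
\emph{Step 1: the formal normal form.}
Take a countable algebraically closed field $\kk_0\subset\CC$
over which all these data are defined, and let $\kk$ be an
algebraic closure of $\kk_0(t)$. By the
Hukuhara-Turrittin-Levelt theorem (see \cite[Chapter 3]{P-S}),
for a suitable $\nu$ there is
$\widehat{H}\in GL_r(\kk((s)))$ which transforms
$\partial_sy=Ay$ into
\begin{equation}\label{NF}
s\partial_sw=(s\partial_sQ+R)w,\qquad y=\widehat{H}w,
\qquad Q=\sum_qqE_q.
\end{equation}
Here $q$ runs over a finite subset of $s^{-1}\kk[s^{-1}]$, and
the $E_q\in M_r(\kk)$ are complementary projectors commuting
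with $R\in M_r(\kk)$. Multiplying the generalized eigenspaces of
$R$ by powers of $s$, we arrange that no eigenvalue of $R$ is a
non-zero integer. A block with $q\neq0$ has no non-zero Laurent
series solution, as one sees from the lowest order term. In the
block $q=0$ the equation reads $(n-R)w_n=0$. Therefore
\begin{equation}\label{YHC}
y=\widehat{H}c,\qquad c\in\kk^r,\quad E_0c=c,\quad Rc=0.
\end{equation}

Every eigenvalue $\rho$ of $R$ on the image of $E_0$ lies in
$\kk_0$. To see this, consider the commuting operators
$\Delta=s\partial_s-sA$ and $\Delta_i=\partial_{t_i}-A_i$ on
$\kk((s))^r$. By \eqref{NF} the generalized kernel $W$ of the
$\kk$-linear operator $\Delta+\rho$ is non-zero and
finite-dimensional. It is stable under $\Delta_i$, since
$[\Delta_i,(\Delta+\rho)^{N+1}]
=(N+1)(\partial_{t_i}\rho)(\Delta+\rho)^N$.
Thus $\Delta|_W$ is a horizontal endomorphism, and its trace
$-\rho\dim W$ is constant.

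Choose $(s^0,t^0)$ in the open set where the system is summable,
with the coordinates of $t^0$ algebraically independent over
$\kk_0$. Set $\sho=\CC[[t-t^0]]$. Then $\kk_0(t)\subset\sho$, and
by Hensel's lemma this inclusion extends to $\kk$. In this way
every non-zero element of $\kk$ becomes an invertible algebraic
series. Until the last lines of the proof, $t-t^0$ is counted
among the variables of all our series.

\medskip\noindent
\emph{Step 2: the parallel transport.}
Let $T(s,h)=\sum_kG_k(s)h^k$ be defined by
$\partial_hT=-TA(s+h)$ and $T(s,0)=I$. For any fundamental
matrix $Y$ we have $T=Y(s)Y(s+h)^{-1}$, whence
$(k+1)G_{k+1}=\partial_sG_k-AG_k$. Let $\delta\in\kk_0[s,t]$ be a
common denominator of $A$ which is divisible by $s$. By induction
$\delta^kG_k$ is a polynomial matrix of degree $\leq Ck$. At
$(s^0,t^0)$ both $Y$ and $Y^{-1}$ are in $\M$ by Lemma \ref{STA}.
Hence $T(s,\delta h)\in\M$ as a series in $(s-s^0,h)$. By Lemma
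\ref{OP2} (v) the same holds as a series in $(s,h)$. Write
$\delta=s^{e_0+1}\delta_1$ with $\delta_1$ invertible in
$\sho[[s]]$. Substituting $h=v/\delta_1$ we obtain
\begin{equation}\label{TGO}
T(s,s^{e_0+1}v)\in\M.
\end{equation}

Let us call $\Phi\in\sho((s))[[u]]$ admissible if
$\Phi(s,s^ev)\in\M$ for some $e\geq0$. By Lemma \ref{OP1} (iii)
this then holds for every $e\geq0$ for which $\Phi(s,s^ev)$ is a
power series. Truncate $y$ to a Laurent polynomial $y^{\flat}$ in
$s$, at so high an order that
\begin{equation}
w(s):=\widehat{H}^{-1}y^{\flat}=\sum_{k\geq0}w_ks^k,
\qquad w_0=c.
\end{equation}
Take $a\in\NN$ such that $s^ay^{\flat}$ and
$H:=s^a\widehat{H}=\sum_nH_ns^n$ have no poles. By \eqref{TGO}
the vector $\Phi=s^aT(s,su)y^{\flat}(s+su)$ is admissible.
Computing $T$ from the formal fundamental matrix
$\widehat{H}s^Re^Q$, we get the decomposition
\begin{equation}\label{DEC}
\Phi=\sum_qe^{q(s)-q(s+su)}\Phi_q,\qquad
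\Phi_q=H(s)E_q(1+u)^{-R}w(s+su)\in\sho[[s,u]]^r.
\end{equation}

\medskip\noindent
\emph{Step 3: removing the exponential factors.}
Let $\Phi^{(e)}$ be the part of the sum \eqref{DEC} over the $q$
with a pole of order $\leq e$. For large $e$ it equals $\Phi$.
Suppose that $e\geq1$ and $\Phi^{(e)}$ is admissible, and put
$u=s^ev$. For each $q$ in $\Phi^{(e)}$, the difference
$q(s)-q(s+su)$ is a combination of the monomials $s^{el-j}v^l$
with $l\geq1$ and $1\leq j\leq e$. Since $el-j\geq l-1$, we have
\begin{equation}
q(s)-q(s+su)=\gamma_qv+\sum_{n\geq1}s^nb_{q,n}(v),
\qquad \deg b_{q,n}\leq2n,
\end{equation}
where $\gamma_q$ is $e$ times the coefficient of $s^{-e}$ in $q$.
The coefficient of $s^n$ in $\Phi_q(s,s^ev)$ is a polynomial in
$v$ of degree $\leq n$. So $\Phi^{(e)}(s,s^ev)$ is a power series
in $\M$ of the shape required in Lemma \ref{SEP}. Its polynomial
part comes from the $q$ with $\gamma_q=0$, that is, it equals
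$\Phi^{(e-1)}(s,s^ev)$. Thus $\Phi^{(e-1)}$ is admissible. By
descending induction we arrive at $\Phi_0\in\M$.

\medskip\noindent
\emph{Step 4: extracting the solution.}
Set $\theta=(1+u)\partial_u$ and let $\Phi_{0,n}(u)$ be the
coefficient of $s^n$ in $\Phi_0$. For any polynomial $p$ we have
\begin{equation}\label{PTH}
\bigl(p(\theta)\Phi_{0,n}\bigr)(0)
=\sum_{k=0}^nH_{n-k}E_0\,p(k-R)\,w_k.
\end{equation}
We apply this to
\begin{equation}
p_n(X)=\Bigl\{\frac{(1-X)_n}{(1)_n}
\prod_{\rho}\frac{(-\rho-X)_{n+1}}{(-\rho)_{n+1}}\Bigr\}^r,
\end{equation}
where $\rho\in\CC\setminus\ZZ$ runs over the non-zero eigenvalues
of $R$ on the image of $E_0$. For $1\leq k\leq n$ each eigenvalue
of $k-R$ on this image is a root of $p_n$ of multiplicity
$\geq r$, so that $E_0p_n(k-R)=0$. Since $p_n(0)=1$, by
\eqref{YHC} the right hand side of \eqref{PTH} reduces to $H_nc$.

The polynomial $p_n$ is a product of a fixed number of factors
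$(a_i-X)_{N_i}/(a_i)_{N_i}$, with $a_i$ independent of $n$ and
$N_i$ equal to $n$ or $n+1$. For a power series $g(u)$ we have
\begin{equation}
\sum_{N\geq0}x^N\frac{(a_i-\theta)_N}{N!}\,g(u)
=(1-x)^{-a_i}g\bigl((1+u)(1-x)-1\bigr).
\end{equation}
Hence $H_nc$ is $\prod_iN_i!/(a_i)_{N_i}$ times the coefficient
of $s^n\prod_ix_i^{N_i}$ in
\begin{equation}
\prod_i(1-x_i)^{-a_i}\cdot
\Phi_0\Bigl(s,\prod_i(1-x_i)-1\Bigr)\in\M.
\end{equation}
By Lemma \ref{OP1} it follows that $s^ay=Hc$ is in $\M$ as a
series in $(s,t-t^0)$. In its first entry the coefficient of
$s^n$ is a polynomial in $t$ of degree $\leq n$. By Lemma
\ref{OP2} (v) this entry is in $\M$ also as a series in $(s,t)$.
In view of \eqref{SUB}, its coefficient of
$s^{a+\nu|n|}t_1^{n_2}\cdots t_{m-1}^{n_m}$ is the coefficient of
$z^n$ in $F$. Therefore $F\in\M$.
\end{proof}

\section{The proof of Theorem \ref{MTM}}\label{sec:4}

We begin with the ``only if'' part. Its proof follows the
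pattern of the integral representations of binomial sums in
\cite{B-L-S}. It suffices to treat a basic multisum
\eqref{BMS}. If $\e_j=1$ and $c_j$ is an integer, then after a
shift of $l_j$ we may assume $c_j=1$. We call such an index $j$
special. The generating function of the lattice points of $\Pi$
is rational, and its denominator is a product of binomials
attached to non-zero lattice vectors $(n,k)$ of the recession
cone. These vectors satisfy $n\neq0$. Hence
\begin{equation}
\sum_{(n,k)\in\Pi\cap\ZZ^{m+r}}\xi^n\eta^k
x_1^{l_1(n,k)}\cdots x_J^{l_J(n,k)}z^n=\frac{P(x,z)}{B(x,z)}
\end{equation}
with polynomials $P,B$ such that $B(x,0)=1$. Let $\mathcal{R}$ be
obtained from $\CC[x]$ by inverting the $x_j$ for non-special
$j$. Define a linear form on $\mathcal{R}$ by
\begin{equation}
\Lambda(x^a)=\prod_{j=1}^J
\Bigl(\frac{\Gamma(c_j+a_j)}{\Gamma(c_j)}\Bigr)^{\e_j}.
\end{equation}
Set $\phi_j=x_j^{c_j-1}e^{-x_j}$ if $\e_j=1$ and
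$\phi_j=x_j^{c_j-2}e^{1/x_j}$ if $\e_j=-1$, and let
$\nabla_j=\phi_j^{-1}\circ\partial_{x_j}\circ\phi_j$. For
$p\in\mathcal{R}$ the functional equation of $\Gamma$ gives
\begin{equation}\label{STO}
\Lambda(\nabla_jp)=
\begin{cases}
-\Lambda(p|_{x_j=0})&\text{if $j$ is special},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
By expanding in powers of $z$ we extend $\Lambda$ to a
$K_m$-linear map from
$\mathcal{R}'=(\mathcal{R}\otimes K_m)[1/B]$ to the fraction
field of $\CC[[z]]$. It commutes with the $\partial_{z_i}$, and
its image $W$ contains $F=\Lambda(P/B)$. Let $W'$ be the sum,
over the special $j$, of the analogous images for $B|_{x_j=0}$ in
the remaining variables. By \eqref{STO}, $W'\subset W$ and $W/W'$
is a quotient of $\mathcal{R}'/\sum_j\nabla_j\mathcal{R}'$. The
latter is the top twisted Gauss-Manin module of $\prod_j\phi_j$
on ${\rm Spec}\,\mathcal{R}[z,1/B]$. By induction on the number
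of special indices we get $W\in\E_m$, and so $M_F\in\E_m$.

\medskip
For the ``if'' part, by Proposition \ref{TRA} it is enough to
prove $\E_m\subset\CS_m$. We first integrate along one variable.

\begin{lemma}\label{ONE}
Let $E$ be a summable connection on a non-empty Zariski open
subset of $\CC^l_t\times\CC_x$. After shrinking this set to a
suitable non-empty Zariski open subset $U$, with projection
$p:U\longrightarrow V=p(U)\subset\CC^l$, the cohomology modules
of $p_+E$ are summable connections on $V$.
\end{lemma}

\begin{proof}
Choose a polynomial $g(t,x)\neq0$ such that $E$ is defined and
free on $\{g\neq0\}$, with a basis $\mathbf{e}$. The cohomology
modules of the direct image are the kernel $H^0$ and the cokernel
$H^1$ of $\nabla_x$. They are holonomic, hence connections on a
non-empty affine open set $V$, over which we may assume that $g$
vanishes identically on no fiber. Put
$U=\{g\neq0\}\cap(V\times\CC)$. Take any point of $V$, which we
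move to $t=0$. Set $g_0=g(0,x)$ and choose $x^0$ with
$g_0(x^0)\neq0$. Near $t=0$ the connection $H^0$ embeds into
$E|_{x=x^0}$, so it is summable.

Let $\sigma$ be a solution of $H^1$ at $t=0$. Denote by $E^0$ the
restriction of $E$ to $t=0$, viewed as a free module over
$\mathcal{A}=\CC[x,1/g_0]$. The constant term of $\sigma$ defines
a linear form $\Lambda:E^0\longrightarrow\CC$ which vanishes on
$\nabla_xE^0$. The module $H^1$ is generated by the classes of
the sections $\omega=v\mathbf{e}$, where $v$ is a row with entries
in $\CC[t,x,1/g]$. Write
$\nabla_t^k\omega/k!\,|_{t=0}=v_k(x)\mathbf{e}$. Since $\sigma$
is horizontal, Taylor's formula gives
\begin{equation}\label{TAY}
\sigma([\omega])=\sum_{k\in\NN^l}t^k\Lambda(v_k\mathbf{e}).
\end{equation}
We decompose $v_k$ into partial fractions:
\begin{equation}\label{PAR}
v_k=\sum_{g_0(\beta)=0}\ \sum_{i\geq1}c_{\beta}(k,i)(x-\beta)^{-i}
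+\sum_{i\geq0}c_{\infty}(k,i)x^i.
\end{equation}

Let us show that the rows $c_{\beta}(k,i)$ and $c_{\infty}(k,i)$
are multisums. There are integers $C,C'$ such that
$P_k=g_0^{C(|k|+1)}v_k$ is a polynomial of degree
$\leq C'(|k|+1)$. In particular the index $i$ in \eqref{PAR} is
bounded linearly in $|k|+1$. For a fundamental matrix $Y(t,x)$ of
$E$ at $(0,x^0)$ we have
\begin{equation}
\sum_kt^kv_k(x)=v(t,x)Y(t,x)Y(0,x)^{-1}.
\end{equation}
By Lemma \ref{STA} this is in $\M$ as a series in $(t,x-x^0)$. By
Lemma \ref{OP2} (iv) and (v), the series $\sum t^kP_k$ is then in
$\M$ in the variables $(t,x-\beta)$ for every $\beta\in\CC$. At a
root $\beta$ write $g_0=(x-\beta)^{\mu}g_{\beta}$ with
$g_{\beta}(\beta)\neq0$. Then $c_{\beta}(k,i)$ is the coefficient
of $(x-\beta)^{\mu C(|k|+1)-i}$ in $g_{\beta}^{-C(|k|+1)}P_k$. It
is a multisum by Lemmas \ref{OP2} (iv) and \ref{OP1} (iii). For
$c_{\infty}$ we argue in the same way in the variable $s=1/x$,
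with the reversed polynomials $s^{C'(|k|+1)}P_k(1/s)$ and
$s^{\deg g_0}g_0(1/s)$.

By \eqref{TAY}, \eqref{PAR} and Lemma \ref{OP1} (ii), it remains
to show that the moments $\Lambda((x-\beta)^{-i}\mathbf{e})$ and
$\Lambda(x^i\mathbf{e})$ are multisums in $i$. Put $\zeta=\beta+s$
or $\zeta=1/s$, and expand $\kappa=1/(x-\zeta)$ in
$\mathcal{A}[[s]]$. Up to a sign and a shift, the moments are the
coefficients of the formal Cauchy transform
$y=\Lambda(\kappa\mathbf{e})$, a column of power series in $s$.
Write $\nabla_x\mathbf{e}=A(x)\mathbf{e}$ in $E^0$. From
$\Lambda(\nabla_x(\kappa\mathbf{e}))=0$ and
$\partial_x\kappa=-\partial_{\zeta}\kappa$ we get
\begin{equation}
\frac{dy}{d\zeta}=A(\zeta)y+b(\zeta),\qquad
b(\zeta)=\Lambda\Bigl(\frac{A(x)-A(\zeta)}{x-\zeta}\,
\mathbf{e}\Bigr).
\end{equation}
The divided difference has entries in
$\mathcal{A}\otimes_{\CC}\mathcal{A}$, so $b$ is rational. Thus
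each entry of $y$ generates a subquotient of an extension of the
generic fiber of $E^0$ by the trivial module. By Lemma \ref{STA}
this subquotient is in $\CS_1$. Proposition \ref{TRA} now gives
$y\in\M$.
\end{proof}

\begin{proposition}\label{DIR}
Let $E$ be a summable connection on a smooth variety $X$ and
$\pi:X\longrightarrow\CC^m$ a morphism. Then the generic fibers
of the cohomology modules of $\pi_+E$ belong to $\CS_m$.
\end{proposition}

\begin{proof}
We use induction on $\dim X$. We may assume that $X$ is
irreducible and $\pi$ is dominant, since the generic fibers
vanish otherwise. Recall that $\CS_m$ is closed under subquotients
and extensions. For a smooth closed subvariety
$i:Z\hookrightarrow X$ with complement $j:X'\hookrightarrow X$
there is a distinguished triangle
\begin{equation}
i_+(E|_Z)[\dim Z-\dim X]\longrightarrow E\longrightarrow
j_+(E|_{X'})\overset{+1}{\longrightarrow}
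\end{equation}
(see \cite[Proposition 1.7.1]{H-T-T}), and $E|_Z$ is summable.
Removing smooth strata one after another and using the induction
hypothesis, we may therefore replace $X$ by any non-empty Zariski
open subset.

Set $d=\dim X-m$. After shrinking $X$, the map $\pi$ factors as a
finite \'etale map onto an open set $U\subset\CC^m\times\CC^d$
followed by the projection. By Lemma \ref{STA} (ii) we may assume
$X=U$. If $d=0$, there is nothing more to prove. If $d>0$, we
shrink $U$ as in Lemma \ref{ONE} and write $\pi=\pi'\circ p$, where
$p:U\longrightarrow V$ forgets the last coordinate. Then
$\pi_+E=\pi'_+p_+E$, and the cohomology modules of $p_+E$ are
summable connections on $V$. As $\dim V<\dim X$, the assertion
follows from the induction hypothesis.
\end{proof}

By Lemma \ref{STA} (i) and Proposition \ref{DIR}, every twisted
Gauss-Manin module is in $\CS_m$. Hence $\E_m\subset\CS_m$, and
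Theorem \ref{MTM} is proved.

\begin{proof}[Proof of Corollary \ref{FSO}]
By Arinkin's theorem \cite{Ar}, a rigid irreducible module is
obtained from one of rank one by M\"obius transformations, tensor
products with modules of rank one, and Fourier transforms of
minimal extensions. The first two operations preserve $\CS_1$.
The generic fiber of the Fourier transform of the minimal
extension of $E$ is a subquotient of that of the direct image of
$E\otimes e^{\pm zx}$ along $x$. So the third operation preserves
$\CS_1$ by Proposition \ref{DIR}. Thus $M\in\CS_1$ in both cases.
The matrix $H$ is a solution of the tensor product of the inverse
image of $M$ over $\CC(s)$ and the dual of the module with
fundamental matrix $s^Re^Q$. This dual is an iterated extension of
modules of rank one. Hence Proposition \ref{TRA} applies to the
entries of $s^aH$ for large $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MOM}]
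Let $\Lambda$ be a linear form on $H^d_{\rm dR}(X,\LL)$. Expanding
in $z$, we define a map $\Omega^d(X)[z]\longrightarrow\CC[[z]]$ by
$\eta\mapsto\Lambda([e^{\sum z_iP_i}\eta])$. It induces a
horizontal map on the top twisted Gauss-Manin module of
$\LL\otimes e^{\sum z_iP_i}$ for the projection
$X\times\CC^m\longrightarrow\CC^m$. By Theorem \ref{MTM} the
series $\sum_n\Lambda([P^n\omega])z^n/n!$ is in $\M$, and we
multiply its coefficients by $n!=n_1!\cdots n_m!$.
\end{proof}

\section{The proof of Theorem \ref{CEX}}\label{sec:5}

We need a property of the modules in $\E_1$ which holds whatever
the exponents $\alpha_i$ are. We obtain it by reduction to prime
fields, where these exponents behave like integers. The following
statement is in line with the picture proposed by Kontsevich
\cite{Ko}, and its proof adapts that of Katz's nilpotence theorem
\cite{Ka}. Recall that the $p$-curvature of a differential module
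over $\FF_p(z)$ is the linear endomorphism $\nabla_z^p$.

\begin{proposition}\label{PCU}
Let $M\in\E_1$ and fix a basis of $M$. There is a finitely
generated subring $B\subset\CC$, over which the connection matrix
is defined, with the following property. For every homomorphism
$B\longrightarrow\FF_p$ the reduction of $M$ exists, and each
eigenvalue of its $p$-curvature has the form $(dc/dz)^p$ with $c$
separable algebraic over $\FF_p(z)$.
\end{proposition}

\begin{proof}
After enlarging $B$, any finite number of changes of basis can be
reduced. So the property passes to subquotients and extensions,
and we may assume $M=H^q_{\rm dR}(X/K,\LL)$, where $K=\CC(z)$ and
$X$ now denotes the generic fiber. Choose a smooth projective
compactification $\overline{X}$ of $X$ such that the boundary $D$
has simple normal crossings and $f$ extends to a morphism to
$\PP^1$. Let $P$ be the polar divisor of $f$. For $N\in\NN$
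consider the relative complexes
\begin{equation}
C_k^j=\Omega^j_{\overline{X}}(\log D)\bigl(ND+(k+j)P\bigr),
\qquad C^{\bullet}=\bigcup_{k\geq0}C_k^{\bullet}
\end{equation}
with the differential of $\LL$ (cf.\ \cite{E-S-Y}). Along a
component $\{x_1=0\}$ of $D$ not contained in $P$, the operator
$\nabla_{x_1\partial_1}$ acts on the terms with a pole of exact
order $e$ by $\rho-e$, where $\rho\in\CC$ is the residue. We fix
$N$ so large that all these numbers are non-zero for $e>N$. Then
$C^{\bullet}$ is quasi-isomorphic to the meromorphic de Rham
complex, and so it computes $M$.

Cover $\overline{X}$ by finitely many affine charts $U$ with
\'etale coordinates $x_i$ adapted to $D$. Put
$\theta_i=x_i\partial_i$ for the coordinates which define $D$ and
$\theta_i=\partial_i$ for the others. The coordinates also give a
lift of $\partial_z$ to $U$. The common zeros of the $\theta_if$
on $U\setminus P$ are the critical points of $f$ on the strata of
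$(\overline{X},D)$. On them $f$ takes only finitely many values
$c_j\in\overline{K}$. At such a point with value $c_j$, the chain
rule gives $\partial_zf=dc_j/dz$. By the Nullstellensatz there is
a power $\chi\in K[\zeta]$ of $\prod_j(\zeta-dc_j/dz)$ such that
in every chart
\begin{equation}\label{NUL}
\chi(\partial_zf)=\sum_ih_i\,\theta_if,\qquad
h_i\in\sho(U\setminus P).
\end{equation}

Spread out all these data over $S={\rm Spec}\,B[z,1/\delta]$ with
$\delta$ monic. We may assume that $B$ contains the $\alpha_i$ and
the inverses of the multiplicities of $P$, and that the $c_j$ lie
in a finite \'etale algebra over $S$. The section $df$ of
$\Omega^1(\log D)(P)$ vanishes nowhere on $P$, and
$C^{\bullet}_{k+1}/C^{\bullet}_k$ is a twist of its Koszul complex
on $P$. Hence $C_0^{\bullet}\longrightarrow C^{\bullet}$ is a
quasi-isomorphism, also after any base change. So the relative
hypercohomology modules of $C^{\bullet}$ are coherent on $S$. After
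shrinking $S$ they are free and commute with base change, together
with their Gauss-Manin connections.

Now reduce by $B\longrightarrow\FF_p$. On an affine open subset of
a chart, $C^{\bullet}$ is the Koszul complex of the commuting
operators $\nabla_{\theta_i}$, and the Gauss-Manin connection is
induced by $\nabla_z$ acting on the coefficients. Since the
$\alpha_i$ now lie in $\FF_p$, the forms $\alpha_idg_i/g_i$ do not
contribute to the $p$-curvature of $\LL$, and we have
\begin{equation}
\nabla_z^p=(\partial_zf)^p,\qquad
\nabla_{\theta_i}^p-\nabla_{\theta_i^p}=(\theta_if)^p,
\end{equation}
where $\theta_i^p$ is $\theta_i$ or $0$. The $\nabla_{\theta_i}$
act by zero on the Koszul cohomology, and hence so do the
$(\theta_if)^p$. Let $\chi^{(p)}$ be obtained from $\chi$ by
raising its coefficients to the $p$-th power. The $p$-th power of
\eqref{NUL} shows that $\chi^{(p)}(\nabla_z^p)$ annihilates the
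cohomology of $C^{\bullet}$ on every intersection of charts. The
\v{C}ech spectral sequence is compatible with the Gauss-Manin
connections (see \cite[Section 3]{Ka}). Therefore
$\chi^{(p)}(\nabla_z^p)$ is nilpotent on the reduction of $M$. The
roots of $\chi^{(p)}$ are the $(dc_j/dz)^p$, and the assertion
follows.
\end{proof}

Suppose now that the sequence $(u_n)$ of Theorem \ref{CEX} is a
multisum. Then $F=\sum_nu_nz^{2n}/(2n)!$ is in $\M$, and
$M_F\in\E_1$ by Theorem \ref{MTM}. The recurrence and the initial
values give
\begin{equation}\label{LEM}
(1-z^4)F''-2z^3F'=F.
\end{equation}
So $M_F$ is a non-zero quotient of the module of rank two defined
by \eqref{LEM}. Set $w=(1-z^4)^{-1/2}$. In that module we have
$(F\pm F'/w)'=\pm w\,(F\pm F'/w)$. By Jacobson's formula, the
eigenvalues of its $p$-curvature for odd $p$ are
$\pm(w^p+\partial_z^{p-1}w)$. Write $w=w^p(1-z^4)^{(p-1)/2}$, and
let $A_p\in\FF_p$ be the coefficient of $z^{p-1}$ in the last
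factor. As this factor has degree $2p-2$, we get
\begin{equation}\label{CAR}
\partial_z^{p-1}w=-A_pw^p.
\end{equation}
Hence the eigenvalues are $\pm\bigl((1-A_p)w\bigr)^p$.

Take $B$ as in Proposition \ref{PCU} for $M_F$. Enlarge it so that
it contains $\sqrt{-1}$ and the quotient map above can be reduced.
The ring $B$ maps to a number field, and hence to $\FF_p$ for
infinitely many $p$. Choose such a prime $p\geq13$. It satisfies
$p\equiv1\pmod4$. By Proposition \ref{PCU} we have
$(1-A_p)w=dc/dz$ for some $c$ separable over $\FF_p(z)$. We apply
$\partial_z^{p-1}$ to this equality. Since $\partial_z^pc=0$, it
follows from \eqref{CAR} that $A_p(1-A_p)=0$.

On the other hand, write $p=a^2+b^2$ with $a$ odd. By Gauss's
congruence
\begin{equation}
A_p=(-1)^{(p-1)/4}\binom{(p-1)/2}{(p-1)/4}\equiv\pm2a\pmod p.
\end{equation}
The integers $2a$ and $2a\pm1$ are non-zero and of absolute value
less than $2\sqrt{p}+1<p$. Hence $A_p\neq0,1$. This contradiction
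proves Theorem \ref{CEX}.

\begin{remark}
The sequence $(u_n)$ grows faster than exponentially.
Garoufalidis \cite[Question 1]{G} asked whether every holonomic
sequence of integers with at most exponential growth is a
multisum. For multisums in the sense of Definition \ref{MS},
Theorem \ref{MTM} shows that an affirmative answer would follow
from the Bombieri-Dwork conjecture. We do not answer this question
unconditionally, nor do we give an algorithm which decides whether
a given module belongs to $\E_m$.
\end{remark}

\end{document}
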